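\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bD}{\mathbb D}
\newcommand{\bT}{\mathbb T}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bF}{\mathbf F}
\newcommand{\bg}{\mathbf g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\keywords{And\^o dilation, bidisk, bounded holomorphic function, retraction, approximation property, Grothendieck's theorem, stable rank}
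\subjclass[2020]{Primary 46J15; Secondary 32A38, 46B03, 46B28, 47A13, 47A20}

\title[Universality of $H^\infty$ of the bidisk]{Universality of the Algebra of Bounded Holomorphic Functions on the Bidisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dilation theory attaches the algebra $H^\infty(\bD)$ to a single contraction and, by And\^o's theorem, the algebra $H^\infty(\bD^2)$ to a commuting contractive pair. Since three commuting contractions need not dilate, one might expect $H^\infty(\bD^2)$ to be simpler than its relatives in more variables. We prove that it contains all of them as retracts. If $B$ is the open unit ball of any separable complex Banach space, then there are a holomorphic map $\bF\colon\bD^2\to B$ and a unital homomorphism $\cE\colon H^\infty(\bD^2)\to H^\infty(B)$ with $\cE(h\circ\bF)=h$ for all $h$.

It follows that the Banach spaces $H^\infty(\bD^d)$, $d\ge2$, are all isomorphic and fail the approximation property, and that Grothendieck's theorem fails for the bidisk algebra. It also follows that $H^\infty(\bD^2)$ has infinite stable rank, and has a contractive representation by $3\times3$ matrices with no dilation.
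\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the success of the Sz.-Nagy--Foias theory \cite{NF} comes from the fact that it translates questions about a contraction into questions about $H^\infty(\bD)$, an algebra with a great deal of structure. We record the part of that structure which concerns us. We write $A(\bD^d)$ for the functions in $H^\infty(\bD^d)$ which are continuous on the closed polydisk.

\begin{thmA}
\begin{enumerate}
\item {\rm(Bourgain \cite{BoG,BoActa}.)} Every bounded operator from $A(\bD)$ to a Hilbert space is $2$-summing, and $A(\bD)^*$ has cotype $2$. The space $H^\infty(\bD)$ has the Dunford--Pettis property and is a Grothendieck space.
\item {\rm(Treil \cite{Treil}, Su\'arez \cite{Suarez}.)} The algebra $H^\infty(\bD)$ has Bass stable rank $1$, and its maximal ideal space has covering dimension $2$.
\end{enumerate}
\end{thmA}

And\^o's theorem \cite{Ando} extends the dilation theorem to commuting contractive pairs, and Parrott's example \cite{Parrott} shows that it goes no further. For this reason the bidisk has realization and interpolation theorems which the tridisk lacks; see \cite{AM}. Ball and Sau \cite{BS} have built a model theory for pairs on And\^o's theorem, including a complete unitary invariant and a description of the joint invariant subspaces. They point out that these objects are much harder to work with than their one-variable counterparts. Behind this lies a basic question: {\em does function theory on the bidisk resemble that on the disk, or is it already as complicated as function theory in arbitrarily many variables?}

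We show that for the algebra $H^\infty(\bD^2)$ the second alternative holds.

\begin{thmB}
Let $B$ be the open unit ball of a separable complex Banach space $X$. There are a holomorphic map $\bF\colon\bD^2\to B$ and a unital algebra homomorphism $\cE\colon H^\infty(\bD^2)\to H^\infty(B)$, of norm one, such that
$$
\cE(h\circ\bF)=h\quad\text{for all }h\in H^\infty(B).
$$
\end{thmB}

For example, $H^\infty(\bD^d)$ is isometrically both a subalgebra and a quotient algebra of $H^\infty(\bD^2)$, for every $d$. Every assertion of Theorem A then fails in two variables, and more is true.

\begin{thmC}
\begin{enumerate}
\item The Banach spaces $H^\infty(\bD^d)$, $d=2,3,\dots$, are mutually isomorphic.
\item The dual of every separable Banach space is isometric to a norm-one complemented subspace of $H^\infty(\bD^2)$. Hence $H^\infty(\bD^2)$ fails the approximation property and the Dunford--Pettis property, and is not a Grothendieck space.
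\item For every $\eta>0$, the identity of every finite-dimensional normed space factors through $A(\bD^2)$ with constant at most $1+\eta$. Hence $A(\bD^2)^*$ has no finite cotype, and some bounded operator from $A(\bD^2)$ to $\ell^2$ is not $2$-summing.
\item There is a contractive unital homomorphism $H^\infty(\bD^2)\to M_3(\bC)$ which is not completely contractive, and one into the operators on $\ell^2$ which is not completely bounded.
\item The Bass stable rank of $H^\infty(\bD^2)$ is infinite. Its maximal ideal space contains analytic polydisks of every dimension, and so has infinite covering dimension.
\end{enumerate}
\end{thmC}

Let us place these statements among earlier work. Whether the linear structure of a space of analytic functions determines the number of variables is an old problem; see \cite{Pel}. Mityagin and Pe\l czy\'nski \cite{MP} distinguished the disk algebra from its analogues in several variables. Bourgain proved that $d$ is an isomorphic invariant of $H^1(\bD^d)$ \cite{BoH1} and of $A(\bD^d)$ \cite{BoDim}. Part (1) shows that the corresponding statement for $H^\infty$ is false. For background on parts (2) and (3) we refer to \cite{GK,Pisier}. A Banach space with the universal property in part (2) was first constructed by Johnson \cite{Johnson}. To our knowledge the questions answered by parts (1)--(3) and (5) were open. Positive algebraic results are available for smaller algebras on the polydisk, such as the slice algebra; see \cite{BW}.

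Part (4) marks the limit of And\^o's theorem, which says that every contractive unital representation of $A(\bD^2)$ dilates, and so is completely contractive. The representations in part (4) are pulled back from those of Parrott type \cite{Parrott,Paulsen}, which were recently used for the tetrablock in \cite{MR}.

The proof of Theorem B has three stages.

\smallskip\noindent
\textbf{1. Lifts.} We choose $\bF$ so that every polynomial map into $B$ is a limit of translates of $\bF$ by automorphisms. Each such map then lifts to the maximal ideal space of $H^\infty(\bD^2)$. This combines universal functions \cite{Heins} with Hoffman's construction of analytic disks \cite{Hoffman}. The difficulty is to choose lifts which agree at points having the same image in $B$.

\smallskip\noindent
\textbf{2. Extremal lifts.} We obtain approximate agreement over one small ball at a time, in the manner of the partite construction of Ramsey theory \cite{NR}. A minimax problem produces a lift whose modulus attains its maximum on a curve in a level set. In the bidisk any finitely many points of the torus can be linked by a connected family of curves close to the boundary, and the maximum principle makes the lift constant on this family. Here we use a gluing of the kind introduced by Poletsky \cite{Poletsky} and an estimate modelled on Julia's lemma.

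\smallskip\noindent
\textbf{3. The retraction.} Compactness gives a section over $B$ which is analytic along real lines. The holomorphic part of its Taylor series is $\cE$. This step borrows from the proof of Forelli's theorem \cite{Forelli}.

\smallskip
The paper is arranged as follows. Section \ref{S:lifts} introduces lifts. Section \ref{S:extremal} constructs extremal lifts, and Section \ref{S:level} uses them to control a lift near a level set. Theorem B is proved in Section \ref{S:retraction} and Theorem C in Section \ref{S:apps}.

\section{Lifts of holomorphic maps}\label{S:lifts}

\subsection{Preliminaries}
Points of $\bC^2$ are written $\lambda=(z,w)$, and $m$ is normalized Lebesgue measure on $\bT$ or $\bT^2$. A bounded holomorphic map on $\bD^2$ has radial limits a.e.\ on $\bT^2$, and is their integral against the product Poisson kernel $P_\lambda$ \cite{Rudin}. We use the same letter for the map and its boundary function. For a uniformly bounded sequence, convergence a.e.\ on $\bT^2$ implies pointwise convergence on $\bD^2$, and the latter is locally uniform.

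An {\em automorphism} of $\bD^2$ will mean a pair of automorphisms of $\bD$, such as
$$
\gamma_r(z,w)=\Big(\frac{z+r}{1+rz},\frac{w+r}{1+rw}\Big),\qquad 0<r<1 .
$$
A {\em M\"obius graph} is the graph $C\subset\bD^2$ of an automorphism of $\bD$. It is the image of the diagonal under an automorphism of $\bD^2$, and its boundary $\partial C$ lies in $\bT^2$. We write $c(z)=(1-z)/(1+z)$ for the involution which exchanges $\bD$ and the right half-plane $\bH$. Euclidean norms are denoted by $|\cdot|$.

\begin{lemma}\label{L:bdry}
Let $G,G_k\colon\bD^2\to\bC^M$ be holomorphic and uniformly bounded.
\begin{enumerate}
\item If $G_k\to G$ pointwise on $\bD^2$, then $\int|G|^2\varphi\,dm\le\liminf\int|G_k|^2\varphi\,dm$ for all bounded measurable $\varphi\ge0$. In particular $|G|\le\limsup|G_k|$ a.e.\ on $\bT^2$.
\item Let $C$ be a M\"obius graph. Suppose that at all but finitely many points of $\partial C$ the essential upper limit of $|G|$ on $\bT^2$ is at most $a$. Then $|G|\le a$ on $C$. If equality holds at a point of $C$, then $G$ is constant on $C$.
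\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the boundary functions converge weakly in $L^2$, which gives the first claim. The second follows from Fatou's lemma with $\varphi$ an indicator function. In (2) the Poisson formula gives $\limsup_{\lambda\to p}|G(\lambda)|\le a$ for all but finitely many $p\in\partial C$. Now apply the maximum principle for bounded functions on the disk $C$, and the strict convexity of the Euclidean norm.
\end{proof}

\begin{lemma}\label{L:cutoff}
For $0<\delta<1$ there is a polynomial $\chi$ with $\chi(0)=0$ and $\chi(1)=1$ which maps $\overline\bD$ into the $\delta$-neighborhood of $[0,1]$.
\end{lemma}

\begin{proof}
The function $c(c(\zeta)^\alpha)$, $0<\alpha<1$, lies in $A(\bD)$ and fixes $0$ and $1$. Its range shrinks to $[-1,1]$ as $\alpha\to0$. Approximate its square by a polynomial and add a small affine correction.
\end{proof}

Fix $X\neq\{0\}$ and $B$ as in Theorem B. If $F,F'$ are $X$-valued maps of norm at most $r<1$ and $|\theta|\le1$, then
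\begin{equation}\label{blend}
\|F+\chi(\theta)(F'-F)\|\le r+2\delta .
\end{equation}
By a {\em cutoff} we mean a polynomial as in Lemma \ref{L:cutoff} with $r+2\delta<1$ for the maps at hand. Note that $|\chi|\le2$ on $\overline\bD$.

\subsection{A universal map}

\begin{proposition}\label{P:universal}
There is a holomorphic map $\bF\colon\bD^2\to B$ such that every $X$-valued polynomial $\Phi$ with $\sup_{\bD^2}\|\Phi\|<1$ is a pointwise limit of maps $\bF\circ\gamma_r$.
\end{proposition}

\begin{proof}
Since $X$ is separable, there is a sequence $(\Phi_k)$ of such polynomials having each of them as a uniform cluster point. Put $\Delta_k=(1-1/k)\overline\bD{}^2$, $\bF_0=0$, and
$$
\bF_k=\bF_{k-1}+\chi_k\big((zw)^{N_k}\big)\big(\Phi_k\circ\gamma_{r_k}^{-1}-\bF_{k-1}\big),
$$
where $\chi_k$ is a cutoff, so that $\sup\|\bF_k\|<1$. First choose $N_k$ so large that, whatever $r_k$ is, $\|\bF_k-\bF_{k-1}\|\le2^{-k}$ on $\Delta_k\cup\bigcup_{j<k}\gamma_{r_j}(\Delta_j)$. As $\gamma_r\to(1,1)$ uniformly on $\Delta_k$ when $r\to1$, we can then choose $r_k$ with $\|\bF_k\circ\gamma_{r_k}-\Phi_k\|\le2^{-k}$ on $\Delta_k$.

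The limit $\bF$ satisfies $\|\bF\|\le1$ and $\bF(0)=0$, so it maps into $B$ by the Schwarz lemma. Also $\|\bF\circ\gamma_{r_k}-\Phi_k\|\le2^{1-k}$ on $\Delta_k$.
\end{proof}

We fix this map $\bF$ from now on.

\begin{definition}
Let $Y$ be $\bD$ or $\bD^2$ and let $F\colon Y\to B$ be holomorphic. A {\em lift} of $F$ is a unital homomorphism $\pi\colon H^\infty(\bD^2)\to H^\infty(Y)$ such that $\pi(h\circ\bF)=h\circ F$ for all $h\in H^\infty(B)$.
\end{definition}

Unital homomorphisms $H^\infty(\bD^2)\to H^\infty(Y)$ are contractive. By the theorems of Tychonoff and Montel they form a compact space under pointwise convergence of $\pi(g)(y)$. If $F_k\to F$ pointwise, with $F(Y)\subset B$, and $\pi_k$ is a lift of $F_k$, then every cluster point of $(\pi_k)$ is a lift of $F$. If $\pi$ is a lift of $F$ and $\gamma\colon Y'\to Y$ is holomorphic, then $g\mapsto\pi(g)\circ\gamma$ is a lift of $F\circ\gamma$. The identity is a lift of $\bF$. Hence every polynomial in Proposition \ref{P:universal} has a lift.

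\subsection{Admissible maps and feasible families}\label{S:adm}
Until the end of Section \ref{S:level} we fix the following data:
\begin{itemize}
\item a nonzero finite-dimensional subspace $X_0\subset X$, with a Euclidean norm $|\cdot|$;
\item a tuple $\bg=(g_1,\dots,g_M)$ in $H^\infty(\bD^2)$ with $|\bg|\le1$;
\item a number $\varepsilon>0$.
\end{itemize}
Put $\Omega=B\cap X_0$. A {\em test map} is a holomorphic map $F\colon\bD^2\to X_0$ with $\sup\|F\|<1$. Every test map is an a.e.\ limit of polynomial test maps, namely Taylor polynomials of its dilates. So every test map has a lift.

\begin{definition}
Let $\cB$ be a finite family of open Euclidean balls in $\Omega$ and let $F$ be a test map. A map $G\colon\bD^2\to\bC^M$ is {\em admissible} for $F$ if
\begin{enumerate}
\item[(i)] $G=\pi(\bg)$ for some lift $\pi$ of $F$, and
\item[(ii)] there are vectors $y_D$ $(D\in\cB)$ of norm at most one such that
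$$
|G-y_D|\le\varepsilon\quad\text{a.e.\ on }\{p\in\bT^2:F(p)\in D\}.
$$
\end{enumerate}
We call the $y_D$ {\em constants} for $G$, and write $\cS(F)=\cS_\cB(F)$ for the set of admissible maps. The family $\cB$ is {\em feasible} if $\cS_\cB(F)\ne\emptyset$ for every test map $F$.
\end{definition}

The empty family is feasible. Admissible maps satisfy $|G|\le1$. If $G\in\cS(F)$ and $\gamma$ is an automorphism, then $G\circ\gamma\in\cS(F\circ\gamma)$, with the same constants.

\begin{lemma}\label{L:limit}
Let $F_k,F$ be test maps. Suppose that $F_k\to F$ pointwise on $\bD^2$, and also a.e.\ on $\{p\in\bT^2:F(p)\in\bigcup\cB\}$. Let $G_k\in\cS(F_k)$. Then along a subsequence the $G_k$ and their constants converge, and every such limit is a map $G\in\cS(F)$ together with constants for $G$.
\end{lemma}

\begin{proof}
The subsequence exists by Montel's theorem. A cluster point of the corresponding lifts gives (i). For a.e.\ $p$ with $F(p)\in D$ we have $F_k(p)\in D$ for large $k$. So (ii) follows from Lemma \ref{L:bdry}(1), applied to $G_k$ minus its constant.
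\end{proof}

\begin{lemma}\label{L:common}
If $\cB$ is feasible and $F_1,\dots,F_n$ are test maps, then there are $G_j\in\cS(F_j)$ having the same constants.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being the definition. For $n\ge2$ take a cutoff $\chi$, put $r=1-N^{-2}$, and set
$$
H_N=F_1+\chi\big(2^{-N}(1+z)^N\big)\,(F_2\circ\gamma_r^{-1}-F_1).
$$
As $N\to\infty$ we have $H_N\to F_1$ and $H_N\circ\gamma_r\to F_2$ a.e.\ on $\bT^2$. Apply the induction hypothesis to $H_N,F_3,\dots,F_n$, and then Lemma \ref{L:limit}.
\end{proof}

The next two sections are devoted to the proof of the following result.

\begin{theorem}\label{T:enlarge}
Let $\cB$ be feasible, and let $U\subset\Omega$ be an open Euclidean ball disjoint from $\bigcup\cB$. Then there is an open Euclidean ball $D\subset U$ such that $\cB\cup\{D\}$ is feasible.
\end{theorem}

\section{Extremal lifts}\label{S:extremal}

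In this section and the next, $\cB$ and $U$ are as in Theorem \ref{T:enlarge} and $\cS=\cS_\cB$.

\subsection{The value function}
We identify $\bH^2$ with $\bD^2$ by applying $c$ in each variable. Thus test maps and admissible maps make sense on $\bH^2$, with $(i\mathbb R)^2$ in place of $\bT^2$. Let
$$
e(s)=(e^{-s_1},e^{-s_2}),\qquad s=(s_1,s_2)\in\overline\bH{}^2 .
$$
If $\Phi$ is a polynomial test map, then $\Phi\circ e$ is a test map on $\bH^2$, and $\cS(\Phi\circ e)$ is invariant under translation by the periods $2\pi i\mathbb Z^2$.

\begin{definition}
For a polynomial test map $\Phi$ and $R>0$ put
$$
\mu_R(\Phi)=\sup\{|G(s)|^2: G\in\cS(\Phi\circ e),\ \re s_1=\re s_2=R\}.
$$
For $x\in\Omega$ let $\cP_x$ be the set of polynomial test maps equal to $x$ on $\{zw=0\}$, and put
$$
v(x)=\inf\{\mu_R(\Phi):\Phi\in\cP_x,\ R>0\}\in[0,1].
$$
\end{definition}

\begin{lemma}\label{L:value}
\begin{enumerate}
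\item $\mu_R(\Phi)$ is nonincreasing in $R$, and upper semicontinuous in $\Phi$ for the supremum norm. The function $v$ is upper semicontinuous.
\item If $\Phi\in\cP_x$, then $|G(1+it,1+it)|^2\ge v(x)$ for some $G\in\cS(\Phi\circ e)$ and some $t\in[-\pi,\pi]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Monotonicity follows from the Poisson formula on $\{\re s_1,\re s_2>R\}$. By periodicity we may require $|\operatorname{Im}s_j|\le\pi$ in the definition of $\mu_R$. Lemma \ref{L:limit} then shows that the supremum is attained and is upper semicontinuous. The claim about $v$ follows, since $\Phi+x'-x\in\cP_{x'}$ for $\Phi\in\cP_x$ and $x'$ near $x$.

(2) For $R>1$ choose $G$ and $s$ attaining $\mu_R(\Phi)\ge v(x)$, with $|\operatorname{Im}s_j|\le\pi$. Cauchy's estimates give $|G(R,R)|\ge v(x)^{1/2}-2\pi/R$. By the maximum principle on the diagonal, $|G(1+it,1+it)|\ge v(x)^{1/2}-7/R$ for some real $t$. After a translation by a period we have $|t|\le\pi$. Let $R\to\infty$ and use Lemma \ref{L:limit}.
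\end{proof}

We now touch the graph of $v$ from above by a paraboloid. Let $U$ have center $x_0$ and radius $r_0$, and put $\beta=2/r_0^2$. The upper semicontinuous function $v(x)-\beta|x-x_0|^2$ is nonnegative at $x_0$ and negative for $|x-x_0|^2>r_0^2/2$. So it attains its maximum $\beta_0\ge0$ over $\Omega$ at a point $x_*\in U$. Put $q(x)=\beta|x-x_0|^2+\beta_0$. Then
\begin{equation}\label{q}
q\ge v\ \text{ on }\Omega,\qquad q(x_*)=v(x_*),\qquad q\ge1\ \text{ off }U,
\end{equation}
and there is a real affine function $L$ with
\begin{equation}\label{L}
q(x)=L(x)+\beta|x-x_*|^2 .
\end{equation}

\subsection{Gluing along the torus}
The next lemma attaches a near-minimizer for $v$, at a very fine scale, to most boundary points at which $F\in U$.

\begin{lemma}\label{L:glue}
Let $F\in\cP_{x_*}$, $W=\{p\in\bT^2:F(p)\in U\}$ and $0<\eta<1$. There are $F'\in\cP_{x_*}$, $\delta\in(0,\eta)$ and a compact set $K\subset W$ with $m(W\setminus K)<\eta$ such that:
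\begin{enumerate}
\item[(a)] $|F'-F|<\eta$ on $\bT^2\setminus W$ and on $(1-\eta)\overline\bD{}^2$;
\item[(b)] every $G\in\cS(F'\circ e)$ satisfies
$$
|G((\delta,\delta)+it)|^2\le q(F(e(it)))+\eta\quad\text{whenever }t\in\mathbb R^2,\ e(it)\in K .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1. A family of near-minimizers.} For $p_0\in W$ choose $\Phi\in\cP_{F(p_0)}$ and $R$ with $\mu_R(\Phi)<q(F(p_0))+\eta$, and put $\Theta=\Phi-F(p_0)$. By Lemma \ref{L:value}(1), for all $p$ in an open neighborhood $O\subset W$ of $p_0$ we have
$$
F(p)+\Theta\in\cP_{F(p)},\qquad \mu_R(F(p)+\Theta)<q(F(p))+\eta .
$$
Countably many of these neighborhoods cover $W$. Hence there are finitely many triples $(O_j,\Theta_j,R_j)$ and disjoint compact sets $K_j\subset O_j$ whose union $K$ satisfies $m(W\setminus K)<\eta$. Fix $R\ge\max R_j$. Choose continuous functions $\varphi_j\colon\bT^2\to[0,1]$ with disjoint supports contained in $O_j$ and with $\varphi_j=1$ on $K_j$.

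Since $\Omega$ is convex, $F(p)+\sum_j\varphi_j(p)\Theta_j(u)$ maps $\bT^2\times\overline\bD{}^2$ onto a compact subset of $\Omega$. Replace each $\varphi_j$ by a Laurent polynomial $\psi_j$, uniformly close to it on $\bT^2$, and set
$$
\Psi(\lambda,u)=F(\lambda)+\sum_j\psi_j(\lambda)\Theta_j(u).
$$
If the approximation is good enough, then $\Psi(\bT^2\times\overline\bD{}^2)\subset\Omega$, and $|\Psi(p,u)-F(p)|<\eta$ for $p\in\bT^2\setminus W$ and $u\in\overline\bD{}^2$. By compactness of $K$ and upper semicontinuity we may also assume that
\begin{equation}\label{strict}
\mu_R(\Psi(p,\cdot))<q(F(p))+\eta\qquad(p\in K).
\end{equation}

\smallskip\noindent
\textbf{Step 2. The glued map.} Put $F_N(z,w)=\Psi((z,w),(z^N,w^N))$. Each $\Theta_j$ is divisible by $u_1u_2$. Let $d$ bound the absolute values of the exponents in the $\psi_j$. For $N>d$ the difference $F_N-F$ is a polynomial divisible by $zw$, and on $\overline\bD{}^2$
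\begin{equation}\label{small}
|F_N-F|\le \text{const}\cdot|zw|^{N-d},
\end{equation}
with a constant independent of $N$. By continuity there is $r<1$ such that $\Psi(\lambda,u)\in\Omega$ whenever $r\le|z|,|w|\le1$ and $u\in\overline\bD{}^2$. On the rest of $\overline\bD{}^2$ we have $|zw|\le r$, and \eqref{small} applies. So for large $N$ the map $F_N$ belongs to $\cP_{x_*}$ and satisfies (a).

\smallskip\noindent
\textbf{Step 3. Rescaling.} We claim that (b) holds for large $N$ with $F'=F_N$ and $\delta=R/N$. Otherwise, along a sequence of $N$, there are $G_N\in\cS(F_N\circ e)$ and $t^N\in\mathbb R^2$ which violate (b), with $e(it^N)\to p\in K$. Choose $\tau^N\in(2\pi/N)\mathbb Z^2$ with $|t^N_j-\tau^N_j|\le\pi/N$. Let $\alpha_N(s)=i\tau^N+s/N$, an automorphism of $\bH^2$. Then
$$
F_N(e(\alpha_N(s)))=\Psi\big(e(\alpha_N(s)),e(s)\big)\longrightarrow\Psi(p,e(s))\qquad(s\in\overline\bH{}^2).
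$$
By Lemma \ref{L:limit} a subsequence of $G_N\circ\alpha_N$ converges to some $G\in\cS(\Psi(p,\cdot)\circ e)$. The points
$$
\alpha_N^{-1}\big((\delta,\delta)+it^N\big)=(R,R)+iN(t^N-\tau^N)
$$
are bounded. At a cluster point $s$ of theirs we get $|G(s)|^2\ge q(F(p))+\eta$, contrary to \eqref{strict}.
\end{proof}

\subsection{Existence of extremal lifts}

\begin{theorem}\label{T:extremal}
Let $F$ be a test map which equals $x_*$ on a M\"obius graph $C$. Then there are $G\in\cS(F)$ and $y\in\bC^M$ such that
\begin{equation}\label{extremal}
|G|^2\le q(F)\ \text{ a.e.\ on }\bT^2,\qquad G=y\ \text{ on }C,\qquad |y|^2=q(x_*).
\end{equation}
\end{theorem}

\begin{proof}
After an automorphism we may assume that $C$ is the diagonal. Call a test map equal to $x_*$ on the diagonal {\em good} if the conclusion holds for it. By Lemmas \ref{L:limit} and \ref{L:bdry}(1), a test map which is an a.e.\ limit of good maps is good. Composition with an automorphism which preserves the diagonal also preserves goodness.

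\smallskip\noindent
\textbf{Step 1.} {\em If $F\in\cP_{x_*}$ equals $x_*$ on the diagonal, then $F\circ e$ is good.}

Apply Lemma \ref{L:glue} with $\eta=2^{-k}$ to get $F_k$, $\delta_k$ and $K_k$. By Lemma \ref{L:value}(2) there are $G_k\in\cS(F_k\circ e)$ and $|t_k|\le\pi$ with $|G_k(1+it_k,1+it_k)|^2\ge q(x_*)$. Since $U$ is disjoint from $\bigcup\cB$, property (a) allows us to use Lemma \ref{L:limit}. So along a subsequence $G_k\to G\in\cS(F\circ e)$, and $|G|^2\ge q(x_*)$ at some point of the diagonal.

The translates $G_k(\,\cdot+(\delta_k,\delta_k))$ also converge to $G$. Almost every point of $W$ lies in $K_k$ for all large $k$. Hence (b) and Lemma \ref{L:bdry}(1) give $|G|^2\le q(F\circ e)$ a.e.\ where $F\circ e\in U$. Elsewhere this holds because $q\ge1$ off $U$.

The map $F\circ e$ is continuous and equals $x_*$ at each point $(it,it)$, $t\in\mathbb R$. By Lemma \ref{L:bdry}(2), $G$ is constant on the diagonal and $|G|^2=q(x_*)$ there.

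\smallskip\noindent
\textbf{Step 2.} {\em The general case.}

Let $\Phi$ be a polynomial test map equal to $x_*$ on the diagonal. For a cutoff $\chi$ and $r=e^{-a}$, $a>0$, put
$$
F_a=x_*+\chi(zw)\,(\Phi\circ\gamma_r^{-1}-x_*).
$$
This test map is holomorphic near $\overline\bD{}^2$ and equals $x_*$ on the two axes and on the diagonal. Its Taylor polynomials, taken by total degree, equal $x_*$ on the same three lines and converge uniformly. By Step 1, $F_a\circ e$ is good. Hence so is $s\mapsto F_a(e(as))$. As $a\to0$,
$$
F_a(e(as))\longrightarrow\Phi(c(s_1),c(s_2))\qquad(s\in\overline\bH{}^2).
$$
So $\Phi$ is good. Finally, an arbitrary test map equal to $x_*$ on the diagonal is an a.e.\ limit of such polynomials $\Phi$, namely Taylor polynomials of its dilates.
\end{proof}

\section{Lifts which are nearly constant near a level set}\label{S:level}

\subsection{Finitely many boundary points}
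For a polynomial map $F$ and $p\in\bT^2$ let
$$
\cD_p(F)=\int_\bT\frac{|F(\zeta p)-F(p)|^2}{|\zeta-1|^2}\,dm(\zeta).
$$
This is the local Dirichlet integral \cite{RS} of the slice $\zeta\mapsto F(\zeta p)$ at $\zeta=1$. The essential point of the next result is that $G$ and $y$ do not depend on $p$, and the bound does not depend on the number of points.

\begin{theorem}\label{T:julia}
Let $F$ be a polynomial test map and let $\Lambda\subset\bT^2$ be a nonempty finite set on which $F=x_*$. There are $G\in\cS(F)$ and $y$ with $|y|\le1$ such that, for all $p\in\Lambda$ and $0<r<1$,
\begin{equation}\label{julia}
\int_{\bT^2}|G-y|^2P_{rp}\,dm\le16\beta(1-r)\cD_p(F)+4\beta\int_{\bT^2}|F-x_*|^2P_{rp}\,dm .
\end{equation}
\end{theorem}

\begin{proof}
\textbf{Step 1. A connected family of level curves.} Let $\Lambda_1,\Lambda_2\subset\bT$ be the coordinate projections of $\Lambda$. For $(\xi,\omega)\in\bT^2$ put
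\begin{equation}\label{sigma}
\sigma_{\xi,\omega}(z,w)=\sqrt{c(\bar\xi z)}\,\sqrt{c(\bar\omega w)},
\end{equation}
with principal square roots. This function has positive real part on $\bD^2$. For $\kappa>0$ the set
$$
C_{\xi,\omega}=\{\sigma_{\xi,\omega}=\kappa\}=\{c(\bar\xi z)\,c(\bar\omega w)=\kappa^2\}
$$
is a M\"obius graph, because $s\mapsto\kappa^2/s$ is an automorphism of $\bH$. Moreover $\sigma_{\xi,\omega}$ has the limit $\kappa$ at all but two points of $\partial C_{\xi,\omega}$. The graph contains the three points
\begin{equation}\label{three}
(0,\omega c(\kappa^2)),\qquad(\xi c(\kappa^2),0),\qquad c(\kappa)\,(\xi,\omega).
\end{equation}
So two of these graphs intersect whenever they share $\xi$ or share $\omega$.

Fix a cutoff $\chi$, and for $0<\kappa<1$ define the test map
$$
F_\kappa=x_*+\chi(\theta_\kappa)(F-x_*),\qquad
\theta_\kappa=\prod_{(\xi,\omega)\in\Lambda_1\times\Lambda_2}\frac{\sigma_{\xi,\omega}-\kappa}{\sigma_{\xi,\omega}+\kappa}.
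$$
Then $|F_\kappa-x_*|\le2|F-x_*|$, and $F_\kappa\to F$ a.e.\ as $\kappa\to0$. For each $(\xi,\omega)\in\Lambda_1\times\Lambda_2$ the map $F_\kappa$ equals $x_*$ on $C_{\xi,\omega}$, and has the limit $x_*$ at all but two points of $\partial C_{\xi,\omega}$.

Apply Theorem \ref{T:extremal} to $F_\kappa$ and one of these graphs, to get $G_\kappa$ and $y_\kappa$. By Lemma \ref{L:bdry}(2), $|G_\kappa|\le|y_\kappa|$ on every graph of the family, and if $G_\kappa=y_\kappa$ at one point of such a graph, then $G_\kappa=y_\kappa$ on all of it. Since the family is connected, $G_\kappa=y_\kappa$ on all of the graphs. With $t=c(\kappa)\in(0,1)$, the third point in \eqref{three} gives
\begin{equation}\label{contact}
F_\kappa(tp)=x_*,\qquad G_\kappa(tp)=y_\kappa\qquad(p\in\Lambda).
\end{equation}

\smallskip\noindent
\textbf{Step 2. Moving inward from $tp$ to $rp$.} With $L$ as in \eqref{L}, consider the bounded pluriharmonic function
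$$
u=L(F_\kappa)+|y_\kappa|^2-2\re\langle G_\kappa,y_\kappa\rangle .
$$
Since $L(x_*)=|y_\kappa|^2$, \eqref{contact} gives $u(tp)=0$ for $p\in\Lambda$. By \eqref{extremal} and \eqref{L},
\begin{equation}\label{ubound}
|G_\kappa-y_\kappa|^2\le u+4\beta|F-x_*|^2\quad\text{a.e.\ on }\bT^2 .
\end{equation}
As $F$ is continuous, the Poisson formula gives $\liminf_{\lambda\to p'}u(\lambda)\ge-4\beta|F(p')-x_*|^2$ at every $p'\in\bT^2$.

Fix $p\in\Lambda$. Let $\phi\ge0$ be the harmonic function on $\bD$ with boundary values $4\beta|F(\zeta p)-x_*|^2$. By the minimum principle the harmonic function $u(\zeta p)+\phi(\zeta)$ is nonnegative, and its value at $t$ is $\phi(t)$. For $r<t$, Harnack's inequality gives
$$
u(rp)\le u(rp)+\phi(r)\le\frac{1-r}{1+r}\cdot\frac{1+t}{1-t}\,\phi(t).
$$
Since $|\zeta-t|^2\ge t|\zeta-1|^2$ on $\bT$, we have $\phi(t)\le4\beta\,t^{-1}(1-t^2)\cD_p(F)$. Therefore
$$
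u(rp)\le4\beta\,\frac{(1+t)^2}{t}\,(1-r)\cD_p(F).
$$
Integrate \eqref{ubound} against $P_{rp}$ and insert this bound. Now let $\kappa\to0$, so that $t\to1$. By Lemma \ref{L:limit}, along a sequence $G_\kappa\to G\in\cS(F)$ and $y_\kappa\to y$. Lemma \ref{L:bdry}(1) gives \eqref{julia}.
\end{proof}

\begin{remark}
Step 1 is where the second variable is indispensable. On the disk the level sets of a nonconstant map are discrete, so nothing carries the value $y_\kappa$ from one point of $\Lambda$ to another. By Theorem A(2), Theorem B is indeed false with $\bD$ in place of $\bD^2$.
\end{remark}

\subsection{Enlarging a feasible family}

\begin{proof}[Proof of Theorem \ref{T:enlarge}]
Let $D$ be the ball with center $x_*$ and radius $\rho$, where $\rho$ is so small that $\{|x-x_*|\le3\rho\}\subset U$. We shall find an absolute constant $C_0$ such that every polynomial test map $F$ admits $G\in\cS_\cB(F)$ and $y$, $|y|\le 1$, with
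\begin{equation}\label{goal}
|G-y|^2\le C_0\beta\rho^2\quad\text{a.e.\ on }V=\{p\in\bT^2:F(p)\in D\}.
\end{equation}
This suffices. Indeed, choose $\rho$ so that also $C_0\beta\rho^2\le\varepsilon^2$. Then $\cS_{\cB\cup\{D\}}(F)$ is nonempty for polynomial test maps, and hence for all test maps by Lemma \ref{L:limit}.

We may assume that the open set $V$ is nonempty. We perturb $F$ so that it equals $x_*$ on the grid
$$
\Lambda_N=\{p\in V:p_1^N=p_2^N=1\}.
$$
Let $k_N(z)=N^{-2}(1+z+\dots+z^{N-1})^2$. It equals $1$ at $z=1$ and vanishes at the other $N$-th roots of unity. On $\overline\bD$ we have
\begin{equation}\label{fejer}
\sum_{\omega^N=1}|k_N(\bar\omega z)|=\frac1N\sum_{j=0}^{N-1}|z|^{2j}\le1,\qquad |k_N(z)|\le\frac4{N^2|1-z|^2}.
\end{equation}
Put $F_N=F+H_N$, where
$$
H_N(z,w)=\sum_{p\in\Lambda_N}(x_*-F(p))\,k_N(\bar p_1z)\,k_N(\bar p_2w).
$$
Then $F_N=x_*$ on $\Lambda_N$. By \eqref{fejer}, $|H_N|\le\rho$, and $H_N\to0$ uniformly off each neighborhood of $\overline V$ in $\overline\bD{}^2$. On the neighborhood $\{|F-x_*|<2\rho\}$ we have $F_N\in U$. So $F_N$ is a test map for large $N$. Let $G_N$ and $y_N$ be given by Theorem \ref{T:julia} for $F_N$ and $\Lambda_N$.

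Take $r=1-1/N$ in \eqref{julia}. The slice $H_N(\zeta p)$ is a polynomial of degree less than $4N$. By Bernstein's inequality,
$$
|H_N(\zeta p)-H_N(p)|\le\rho\min(2,4N|\zeta-1|).
$$
So $\cD_p(H_N)\le C_1N\rho^2$ with $C_1$ absolute, while $\cD_p(F)$ is bounded in $p$. Thus, uniformly in $p\in\Lambda_N$,
$$
(1-r)\cD_p(F_N)\le2C_1\rho^2+o(1),\qquad\int|F_N-x_*|^2P_{rp}\,dm\le4\rho^2+o(1).
$$
Let $Q_p\subset\bT^2$ be the square of side $2\pi/N$ centered at $p$. Then $m(Q_p)=N^{-2}$, and $P_{rp}\ge(1+\pi)^{-4}N^2$ on $Q_p$. Hence there is an absolute constant $C_0$ such that for large $N$
\begin{equation}\label{squares}
\int_{Q_p}|G_N-y_N|^2\,dm\le C_0\beta\rho^2\,m(Q_p)\qquad(p\in\Lambda_N).
\end{equation}

We have $F_N\to F$ on $\bD^2$, and also where $F\in\bigcup\cB$ on $\bT^2$. By Lemma \ref{L:limit}, along a subsequence $G_N\to G\in\cS_\cB(F)$ and $y_N\to y$. Let $Q\subset V$ be a closed square. For large $N$ the grid squares which meet $Q$ have their centers in $V$, and their total measure tends to $m(Q)$. Sum \eqref{squares} over them and use Lemma \ref{L:bdry}(1). This gives $\int_Q|G-y|^2dm\le C_0\beta\rho^2m(Q)$, and \eqref{goal} follows by Lebesgue differentiation.
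\end{proof}

\section{Construction of the retraction}\label{S:retraction}

The data $X_0,\bg,\varepsilon$ are no longer fixed. For $a,b\in X$ with $\|a\|+\|b\|<1$ let $f_{a,b}(\zeta)=a+\zeta b$, $\zeta\in\bD$.

\begin{theorem}\label{T:coherent}
There are lifts $\pi_{a,b}$ of the maps $f_{a,b}$ such that, for all $g\in H^\infty(\bD^2)$,
$$
\pi_{a,b}(g)(s)=\pi_{a',b'}(g)(s')
$$
whenever $s,s'\in(-1,1)$ and $a+sb=a'+s'b'$.
\end{theorem}

\begin{proof}
The lifts of each $f_{a,b}$ form a compact space. By Tychonoff's theorem it is enough to prove the following finite statement. Let $f_1,\dots,f_n$ be among the $f_{a,b}$, let $S\subset(-1,1)$ be finite, and let $\bg$ and $\varepsilon$ be as in Section \ref{S:adm}. Then there are lifts $\pi_j$ of $f_j$ with
\begin{equation}\label{approx}
|\pi_j(\bg)(s)-\pi_k(\bg)(s')|\le2\varepsilon\quad\text{whenever }s,s'\in S,\ f_j(s)=f_k(s').
\end{equation}

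Let $X_0$ contain the ranges of the $f_j$, and let $x_1,\dots,x_l$ be the distinct points of the form $f_j(s)$, $s\in S$. For small $\eta>0$ the Euclidean balls $U_i$ of radius $\eta$ about the $x_i$ are disjoint and lie in $\Omega$. Starting from the empty family, apply Theorem \ref{T:enlarge} $l$ times. We obtain a feasible family $\cB=\{D_1,\dots,D_l\}$ with $D_i\subset U_i$. By Lagrange interpolation there are polynomial maps $f_j^\eta$ such that $f_j^\eta(s)\in D_i$ whenever $s\in S$ and $f_j(s)=x_i$, and such that $f_j^\eta\to f_j$ uniformly on $\bD$ as $\eta\to0$.

With $\sigma_{1,1}$ as in \eqref{sigma}, put $\vartheta=c\circ\sigma_{1,1}\colon\bD^2\to\bD$. Then $\vartheta(\zeta,\zeta)=\zeta$. For $s\in(-1,1)$ the set $\{\vartheta=s\}=\{\sigma_{1,1}=c(s)\}$ is a M\"obius graph through $(s,s)$, and $\vartheta$ has the limit $s$ at all but two of its boundary points.

For small $\eta$ each $F_j=f_j^\eta\circ\vartheta$ is a test map. By Lemma \ref{L:common} there are $G_j\in\cS_\cB(F_j)$ with common constants $y_1,\dots,y_l$. Suppose $s\in S$ and $f_j(s)=x_i$. All but two boundary points of $\{\vartheta=s\}$ have a neighborhood in $\bT^2$ on which $F_j\in D_i$ a.e., and so $|G_j-y_i|\le\varepsilon$ a.e. Lemma \ref{L:bdry}(2) gives
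$$
|G_j(s,s)-y_i|\le\varepsilon .
$$
Restrict the lifts which produce the $G_j$ to the diagonal. We obtain lifts of the $f_j^\eta$ which satisfy \eqref{approx}. A joint cluster point as $\eta\to0$ gives the required lifts of the $f_j$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For $g\in H^\infty(\bD^2)$ and $x\in B$ put $\hat g(x)=\pi_{x,0}(g)(0)$. The map $g\mapsto\hat g$ is a unital homomorphism into the functions on $B$, and it sends $h\circ\bF$ to $h$. By Theorem \ref{T:coherent},
\begin{equation}\label{lines}
\hat g(a+sb)=\pi_{a,b}(g)(s)\qquad(-1<s<1),
\end{equation}
where $\pi_{a,b}(g)$ is holomorphic on $\bD$ and bounded by $\|g\|$.

Let $X_0\subset X$ be finite-dimensional. For $\|a\|,\|b\|<1/2$, Cauchy's estimates in \eqref{lines} show that the $k$-th real directional derivative of $\hat g$ at $a$ in the direction $b$ is bounded by $k!\|g\|$. So on $\frac12B\cap X_0$ the function $\hat g$ is Lipschitz, and in real coordinates it has bounded pure partial derivatives of every order. After multiplying by a smooth bump function, Plancherel's theorem shows that it lies locally in every Sobolev space. Hence $\hat g$ is $C^\infty$ near $0$ in $X_0$.

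Write its formal Taylor series at $0$ as $\sum_{j,k\ge0}T_{j,k}(x)$, where $T_{j,k}$ is homogeneous of degree $j$ in $x$ and of degree $k$ in $\bar x$. By \eqref{lines}, for $b\in B\cap X_0$,
$$
\pi_{0,b}(g)(\zeta)=\sum_{n\ge0}\zeta^n\sum_{j+k=n}T_{j,k}(b),
$$
and each coefficient of this power series has modulus at most $\|g\|$. Replace $b$ by $\bar\omega b$ and $\zeta$ by $\omega\zeta$, where $\omega\in\bT$. This multiplies the term with indices $(j,k)$ by $\omega^{2k}$. Averaging over $\omega$ gives $|T_{n,0}(b)|\le\|g\|$ and
$$
\sum_{n\ge0}T_{n,0}(\zeta b)=\int_\bT\pi_{0,\bar\omega b}(g)(\omega\zeta)\,dm(\omega)\qquad(|\zeta|<1).
$$
Thus $\cE g:=\sum_nT_{n,0}$ is holomorphic on $B\cap X_0$ and bounded by $\|g\|$.

These functions are compatible as $X_0$ increases. They define a bounded function on $B$ which is holomorphic on every finite-dimensional section, and hence belongs to $H^\infty(B)$. Passing from a formal series in $x,\bar x$ to its part free of $\bar x$ is a ring homomorphism, so $\cE$ is a unital homomorphism. If $g=h\circ\bF$, then $\hat g=h$ is already holomorphic, so $\cE g=h$.
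\end{proof}

\section{Banach-space structure, representations and ideals}\label{S:apps}

The Banach-space facts quoted in this section can be found in \cite{Woj}.

\begin{proof}[Proof of Theorem C]
\textbf{Proof of (1).} Write $Y_d=H^\infty(\bD^d)$ and $Z=\ell^\infty(Y_2)$. For $d\ge2$ the space $Y_2$ is clearly complemented in $Y_d$. By Theorem B with $X=\ell^\infty_d$, the space $Y_d$ is isometric to a complemented subspace of $Y_2$, and hence of $Z$.

By P.~Beurling's theorem \cite[Chapter VII]{Garnett}, for an interpolating sequence $(t_k)$ in $\bD$ there are $\varphi_k\in H^\infty(\bD)$ with $\varphi_k(t_j)=\delta_{jk}$ and $\sup_\bD\sum_k|\varphi_k|<\infty$. The bounded map $(f_k)\mapsto\sum_kf_k(z_1,z_2)\varphi_k(z_3)$ from $Z$ to $Y_3$ has the left inverse $f\mapsto(f(\cdot,\cdot,t_k))_k$. So $Z$ embeds complementably in $Y_3$, hence in $Y_2$, and hence in $Y_d$.

Now we use Pe\l czy\'nski's decomposition method. Write $Z\simeq Y_d\oplus Z'$ and $Y_d\simeq Z\oplus Y'$. Since $Z\simeq\ell^\infty(Z)$,
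$$
Z\simeq\ell^\infty(Y_d)\oplus\ell^\infty(Z')\simeq Y_d\oplus Z\simeq Y'\oplus Z\oplus Z\simeq Y'\oplus Z\simeq Y_d .
$$

\smallskip\noindent
\textbf{Proof of (2).} Define $J\colon X^*\to H^\infty(\bD^2)$ and $Q\colon H^\infty(\bD^2)\to X^*$ by
$$
Jx^*=x^*\circ\bF,\qquad Qg=d(\cE g)(0).
$$
Both are contractions, and $QJ=I$. This is the first assertion. Each of the three properties passes to complemented subspaces. The space $\ell^2$ fails the Dunford--Pettis property, and $\ell^1=c_0^*$ is not a Grothendieck space. By Enflo's theorem \cite{Enflo} some separable $X$ fails the approximation property, and then so does $X^*$.

\smallskip\noindent
\textbf{Proof of (3).} Let $X$ be finite-dimensional, and let $J,Q$ be as above. The space $H^\infty(\bD^2)$ is weak-$*$ closed in $L^\infty(\bT^2)$, so it has a predual $Y_*$. Apply the principle of local reflexivity to $Q^*\colon X\to Y_*^{**}$. For each $\delta>0$ it gives $T\colon X\to Y_*$ with $\|T\|\le1+\delta$ and $T^*J=I$.

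For $r<1$ the formula $(J_rx^*)(\lambda)=(Jx^*)(r\lambda)$ defines a contraction $J_r\colon X^*\to A(\bD^2)$, and $J_rx^*\to Jx^*$ weak-$*$ as $r\to1$. Hence $T^*J_r\to I$. For small $\delta$ and $r$ near $1$, the maps $J_r$ and $(T^*J_r)^{-1}T^*$ factor the identity of $X^*$ through $A(\bD^2)$ with constant at most $1+\eta$.

Taking $X^*=\ell^1_n$ and passing to adjoints, we see that $A(\bD^2)^*$ contains the spaces $\ell^\infty_n$ uniformly. So it has no finite cotype. If all bounded operators $A(\bD^2)\to\ell^2$ were $2$-summing, the closed graph theorem would bound their $2$-summing norms by a fixed multiple of their norms. The $2$-summing norm $\sqrt n$ of the identity of $\ell^2_n$ would then be bounded, which is absurd.

\smallskip\noindent
\textbf{Proof of (4).} Let $X$ be $\ell^2_2$ or $\ell^2$. For $h\in H^\infty(B)$ let $\nabla h(0)=(\partial_jh(0))_j$, and define
$$
\varrho(h)=\begin{bmatrix}h(0)&0\\ \nabla h(0)&h(0)I\end{bmatrix}\quad\text{on }\begin{bmatrix}\bC\\X\end{bmatrix}.
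$$
This is a unital homomorphism. If $\|h\|\le1$, the Schwarz--Pick lemma gives $|\nabla h(0)|\le1-|h(0)|^2$, which is the condition for $\|\varrho(h)\|\le1$. So $\varrho\circ\cE$ is a contractive unital homomorphism of $H^\infty(\bD^2)$.

The column formed by the first $n$ coordinates of $\bF$ has norm at most one. Its image under $\varrho\circ\cE$ sends the unit vector $1\oplus0$ to a vector of norm $\sqrt n$. Take $n=2$ for $X=\ell^2_2$, and let $n\to\infty$ for $X=\ell^2$.

\smallskip\noindent
\textbf{Proof of (5).} Recall that a commutative unital ring has Bass stable rank at most $n$ if, whenever $a_1,\dots,a_n,b$ generate the unit ideal, so do $a_1+k_1b,\dots,a_n+k_nb$ for some $k_j$ in the ring. Take $B=\bD^{2n}$, with coordinates $(\xi,\omega)\in\bD^n\times\bD^n$. The functions $\xi_1,\dots,\xi_n$ and $b=1-4\sum\xi_j\omega_j$ generate the unit ideal, and so do their compositions with $\bF$.

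If $H^\infty(\bD^2)$ had stable rank at most $n$, then applying $\cE$ would give $k_j\in H^\infty(B)$ such that the functions $\xi_j+k_jb$ have no common zero. Restrict them to $\omega=\bar\xi$, $|\xi|\le1/2$. We obtain a continuous map of a closed ball into $\bC^n\setminus\{0\}$ which is the identity on the boundary sphere. This contradicts Brouwer's theorem.

Finally, for $B=\bD^d$ the map which sends $x$ to the character $g\mapsto(\cE g)(x)$ is analytic. It is injective because $\cE$ is onto. So the maximal ideal space contains analytic polydisks, and homeomorphic copies of closed cubes, of every dimension.
\end{proof}

\begin{remark}
The homomorphism $\cE$ is obtained by compactness, and no weak-$*$ continuity is claimed. For $X=\ell^2_2$ it cannot be weak-$*$ continuous. Otherwise And\^o's theorem, applied to the images of $z$ and $w$, would make $\varrho\circ\cE$ completely contractive. The method says nothing about the approximation problem for $H^\infty(\bD)$.
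\end{remark}

\end{document}
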